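\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ux}{\underline x}
\newcommand{\uu}{\underline u}
\newcommand{\uv}{\underline v}
\newcommand{\up}{\underline p}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

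\begin{document}

\title[Local existence for generic nonlinear systems]{Local Existence in $C^\infty$ for Generic Nonlinear Systems, without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cauchy problem, local solvability, multiple characteristics}

\begin{abstract}
We show that a smooth system $\D_tu=F(t,x,u,\D_xu)$ with $N$ unknowns and at most $N^2$ variables has local $C^\infty$ solutions, for a dense set of Cauchy data, provided that the first two derivatives of $F$ with respect to $\D_xu$ avoid a proper algebraic set. The system need not be hyperbolic or of principal type. The result follows from an explicit condition on the quadratic terms, which also holds for isometric embeddings in the Janet dimension, for manifolds of dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Cauchy and Kowalewski says two things about an analytic system
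\begin{equation}\label{CP}
\D_tu=F(t,x,u,\D_xu),\qquad u_{|t=0}=h,\qquad x\in\RR^d,\quad u\in\RR^N .
\end{equation}
It has local solutions, and their Cauchy data can be chosen freely. In the $C^\infty$ category the second statement is tied to hyperbolicity, as Lax \cite{La} and Mizohata \cite{Mi} proved for linear equations. The nonlinear case was studied by Wakabayashi \cite{Wak} and by M\'etivier \cite{Me}, who showed that a nonreal characteristic root puts constraints on the data and makes the solutions unstable. This analysis was continued in \cite{LMX}, \cite{LNT}, \cite{NT}.

These results leave a more basic question open. If $F$ is only $C^\infty$ and the system is not hyperbolic, is there {\sl any} datum for which \eqref{CP} has a smooth solution? By Lewy's example \cite{Le}, there may be none. The general positive results rest on a right inverse for the linearized operator. They cover elliptic systems, strongly symmetric positive systems \cite{CC}, and systems of real principal type (Goodman and Yang \cite{GY}, see also \cite{NM}). This accounts for generic systems in at most four variables. But matrices of corank $k$ have codimension $k^2$. From five variables on, real multiple characteristics therefore occur for open sets of systems, with multiplicities which grow with the dimension. We know of no solvability theory, linear or nonlinear, for generic systems in this range.

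One theme of \cite{Me} is that genuinely nonlinear equations need not behave like linear ones. We show here that the nonlinearity removes the difficulty. Let $F(t,x,u,v)$ be real and $C^\infty$ near $\up=(0,\ux,\uu,\uv)$. We say that \eqref{CP} is {\sl densely solvable} at $\up$ if the following holds. For every smooth $h$ with $h(\ux)=\uu$ and $\D_xh(\ux)=\uv$, every $k$ and every $\eps>0$, there is a smooth $\wt h$ with $\|\wt h-h\|_{C^k}\le\eps$ which is the Cauchy datum of a $C^\infty$ solution defined near $(0,\ux)$.

\begin{theorem}\label{generic}
Let $d\ge1$ and $1+d\le N^2$. There is a nonzero polynomial $\mathcal P$, depending only on $d$ and $N$, such that \eqref{CP} is densely solvable at $\up$ whenever
$$\mathcal P\big(\D_vF(\up),\D_v^2F(\up)\big)\ne0 .$$
\end{theorem}

Nothing else is asked of $F$. In particular, an arbitrary smooth source term can be added to the equation.

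The theorem follows from an explicit criterion. Put $n=1+d$ and, for $\xi=(\xi_0,\xi_x)\in\RR^n$,
$$M(\xi)=\xi_0\Id-\xi_x\cdot\D_vF(\up),\qquad p=\det M .$$
The sets of simple and of multiple real characteristics are
$$\Sigma=\{\xi\ne0:\ p=0,\ dp\ne0\},\qquad Z=\{p=0,\ dp=0\}\cup\{0\}.$$
For $\xi\in\Sigma$ the kernel of $M(\xi)$ is spanned by a unit vector $e$, and we set
\begin{equation}\label{q}
q(\xi)=-\D_v^2F(\up)(e\otimes\xi_x,e\otimes\xi_x).
\end{equation}
This is the direction of the mean force produced by a wave of frequency $\xi$.

\begin{definition}\label{defR}
A covector $\xi\in\Sigma$ is {\sl resonant} with $\zeta\ne0$ if $dp(\xi)\zeta=0$ and there is $\vartheta\in\RR^n$ such that
$$dp(\xi)\vartheta=0,\qquad d^2p(\xi)(\vartheta,\zeta)\ne0,\qquad(\RR\xi+\RR\vartheta)\cap Z=\{0\}.$$
The pair $(M,q)$ satisfies {\sl condition} (R) if, for every $\zeta\in Z\setminus\{0\}$, the range of $M(\zeta)$ and the vectors $q(\xi)$, with $\xi$ resonant with $\zeta$, span the whole space.
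\end{definition}

Condition (R) implies $p\not\equiv0$. It is void when $Z=\{0\}$, which is the case of real principal type.

\begin{remark}\label{plane}
Suppose that $\dim Z\le n-3$. Then $\RR\xi+Z$ has dimension at most $n-2$, and $\vartheta$ can be chosen outside this set in the tangent space of $\Sigma$. In this case, resonance just means that $\xi$ is a regular zero of the restriction of $\D_\zeta p$ to $\Sigma$.
\end{remark}

\begin{theorem}\label{crit}
If condition {\rm(R)} holds, then \eqref{CP} is densely solvable at $\up$.
\end{theorem}

\begin{example}
Near the origin of $\RR^4$, with $x_1$ as time and complex unknowns $w,z$, consider
$$\left\{\begin{aligned}
&(\D_1+i\D_2)w=(\D_3+i\D_4)\overline w,\\
&\big(\D_1+i\D_2-2i(x_1+ix_2)\D_3\big)z=f(x)+|\D_2w|^2+i|\D_3w|^2+i|\D_4w|^2 .
\end{aligned}\right.$$
Without its quadratic terms the second equation is Lewy's, and it has no solution for most smooth $f$. Here $p=(\xi_1^2+\xi_2^2)(\xi_1^2+\xi_2^2-\xi_3^2-\xi_4^2)$ and $Z=\{0\}\times\RR^2$. If $a,b\in\RR^2$ are unit vectors, then $\xi=(a,b^\perp)$ is resonant with $\zeta=(0,b)$, with $\vartheta=(a^\perp,b)$. The cokernel of $M(\zeta)$ is the $z$ component, and it is spanned over $\RR$ by the values $-2(a_2^2+i)$ of $q$. Thus the full system has smooth local solutions for every smooth $f$.
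\end{example}

The best known determined system with multiple characteristics is that of isometric embeddings in dimension $n(n+1)/2$. Janet \cite{Ja} and Cartan \cite{Ca} solved it for analytic metrics. Its characteristic variety is singular for $n\ge5$ (\cite{BGY}, \cite{HK}). Our criterion applies to it.

\begin{theorem}\label{isom}
Let $X$ and $Y$ be $C^\infty$ Riemannian manifolds of dimensions $n\ge4$ and $n(n+1)/2$. Every point of $X$ has a neighborhood with a $C^\infty$ isometric embedding into $Y$.
\end{theorem}

Until recently the smooth results were limited to $n\le4$, under conditions on the curvature (see \cite{CC}). The case $n=4$ is treated by Long \cite{Lo}. A preprint of Wang \cite{Wa}, which we know only through its citation in \cite{Lo}, announces smooth local embeddings in the optimal dimension. We therefore claim no priority for Theorem \ref{isom}, and give it as an application of the general criterion. For $n=2$ the statement is false \cite{OA}.

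The proof does not invert the linearized operator. Two waves of frequencies $\xi+\zeta$ and $\xi$, with $|\zeta|\ll|\xi|$ and $\xi$ resonant with $\zeta$, produce a beat of frequency $\zeta$ in the direction $q(\xi)$. We use these beats to cancel the part of the error which lies near $Z$. An error of size $\lambda^{-\omega}$ and frequency $\lambda$ is removed by about $\lambda$ waves, of size about $\lambda^{-\omega/2}$ and frequency $\lambda^{1.95}$. Their frequencies are arranged so that all the other quadratic and cubic interactions stay away from $Z$, and can be removed by linear geometric optics. What is left has size about $\lambda^{-2\omega}$. Since $2>1.95$, the exponent $\omega$ improves at each step, and the scheme converges in $C^\infty$.

Cancelling an error by the square of an oscillation is Nash's idea \cite{Na}, and correcting the amplitudes at fixed frequency goes back to K\"all\'en \cite{Ka}. Linearizing at an auxiliary solution to gain surjectivity is Coron's return method \cite{Co}. We also use Lax's construction \cite{La}, the rectification of waves known in nonlinear optics \cite{JMR}, and the microlocal inversion of restricted ray transforms (see \cite{GU}).

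We do not prescribe the Cauchy datum exactly. The range $1+d>N^2$, where $M$ vanishes on a line, is not covered by Theorem \ref{generic}. For quasilinear systems $q=0$, and we obtain nothing beyond real principal type.

Section 2 states a general perturbation theorem and reduces it to one step of the iteration. This step is carried out in Sections 3 and 4. Theorems \ref{generic} and \ref{isom} are proved in Sections 5 and 6.

\section{A perturbation theorem}

In Sections 2 to 4, $x$ denotes the variable of $\RR^n$, $B_r$ is the closed ball of radius $r$ centered at $0$, $B=B_1$, and $\|\cdot\|_k$ is the norm of $C^k(B)$. Consider real operators
$$\Phi_\sigma(U)=G(\sigma,x,U,\D U)$$
and a function $U_*\in C^\infty(B)$ with $\Phi_0(U_*)=0$. The function $G$ is smooth near the values taken by its arguments at $(0,U_*)$. We write $\Phi'$, $\Phi''$, $\Phi'''$ for the derivatives of $\Phi_\sigma$ at $U$, and $G''$ for the Hessian of $G$ in its last argument. The following assumption allows part of the linearized system to be solved algebraically.

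\begin{assumption}\label{red}
For $(\sigma,U)$ near $(0,U_*)$ in $\RR\times C^2(B)$, there are a first order $m\times m$ system $L$, a differential operator $T$ of order $\ell\le1$, and matrices $\iota,\pi,K$, such that
\begin{equation}\label{TL}
\Phi'T=\iota L,\qquad\Phi'K+\iota\pi=\Id .
\end{equation}
Their coefficients are real smooth functions of $(\sigma,x,U,\D U,\D^2U)$. At $(0,U_*)$, $L=M(\D)=\sum M_j\D_j$ has constant coefficients, and
$$q(\xi)=\pi G''\big(T^0(\xi)e\otimes\xi,\,T^0(\xi)e\otimes\xi\big),\qquad\xi\in\Sigma,$$
does not depend on $x$. Here $e$ is a unit vector of $\ker M(\xi)$, and $T^0(\D)$ is the part of order $\ell$ of $T$. Finally, $(M,q)$ satisfies (R).
\end{assumption}

\begin{theorem}\label{pert}
Under Assumption \ref{red}, suppose that $U_\sigma\to U_*$ in $C^\infty(B)$ as $\sigma\to0$. For every $k$ and all small enough $\sigma$, there is $U\in C^\infty(B)$ such that
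$$\Phi_\sigma(U)=0,\qquad\|U-U_\sigma\|_k\le\|\Phi_\sigma(U_\sigma)\|_0^{1/3}.$$
\end{theorem}

\begin{proof}[Proof of Theorem $\ref{crit}$]
Take $\ux=0$. By Borel's lemma there is a smooth $u_0$, with datum $h$, which solves \eqref{CP} to infinite order at the origin. The substitution $u(\sigma t,\sigma x)=\uu+\sigma U(t,x)$ gives
$$\Phi_\sigma(U)=\D_tU-F(\sigma t,\sigma x,\uu+\sigma U,\D_xU).$$
It turns $u_0$ into a family $U_\sigma$ which converges to a linear function $U_*$, with $\Phi_\sigma(U_\sigma)=O(\sigma^\infty)$. Assumption \ref{red} holds with $T=\iota=\pi=\Id$ and $K=0$. We obtain solutions $u$ on $B_\sigma$ with $u-u_0=O(\sigma^\infty)$ in $C^k$. To define $\wt h-h$, multiply $(u-u_0)_{|t=0}$ by a cut-off function at scale $\sigma$.
\end{proof}

We write $a=O_\kappa(\delta)$ when $|\D_x^\gamma a|\le C_\gamma\delta\kappa^{|\gamma|}$ for all $\gamma$. When necessary, functions on $B$ are extended to functions supported in $B_2$, by a linear operator bounded in all the spaces $C^k$ and $H^k$. The letter $\chi$ denotes a smooth even function equal to $1$ on the unit ball and supported in the ball of radius $2$. The smoothing operator $S_\kappa$ is the extension followed by $\chi(D/\kappa)$.

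\begin{prop}\label{step}
There are $k_0$, $\eps_0>0$ and $C_0\ge1$ with the following property. Fix $\omega\ge10C_0$ and a sequence $(A_j)$. If $\lambda$ is large enough and, for all $j\ge0$,
\begin{equation}\label{hyp}
|\sigma|+\|U-U_*\|_{k_0}\le\eps_0,\quad\|U\|_{k_0+j}\le A_j\lambda^j,\quad\|\Phi_\sigma(U)\|_j\le A_j\lambda^{j-\omega},
\end{equation}
then there is a real function $v$ such that, with $\Lambda=\lambda^{1.95}$,
$$v=O_\Lambda(\lambda^{C_0-\omega/2}),\qquad\|\Phi_\sigma(U+v)\|_0\le\lambda^{C_0-2\omega}.$$
The threshold for $\lambda$ and the implied constants depend only on $\omega$ and $(A_j)$.
\end{prop}

\begin{proof}[Proof of Theorem $\ref{pert}$]
We may assume $\Phi_\sigma(U_\sigma)\ne0$. Let $\omega_0=100(k+k_0+C_0)$, and define $\lambda_0$ by $\lambda_0^{-\omega_0}=\|\Phi_\sigma(U_\sigma)\|_0$. Then $\lambda_0\to\infty$ as $\sigma\to0$. Put $\lambda_{i+1}=\lambda_i^{1.97}$. Starting from $U^0=U_\sigma$, we construct functions $U^i$ and a nondecreasing sequence $\omega_i$ such that
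\begin{equation}\label{ind}
\|\Phi_\sigma(U^i)\|_0\le\lambda_i^{-\omega_i},\qquad\|U^{i+1}-U^i\|_j\le C_j\lambda_i^{1.96j-0.4\omega_i}.
\end{equation}
Here $C_j$ is the constant in $\|S_\kappa v\|_j\le C_j\kappa^j\|v\|_0$.

Suppose that $U^i$ has been found. Adding the previous increments, we get the first condition of \eqref{hyp} and $\|U^i\|_{k_0+j}\le A_j\lambda_i^{0.999j}$, with $A_j$ independent of $i$ and $\sigma$. Hence $\|\Phi_\sigma(U^i)\|_l\le A_l'\lambda_i^{0.999l}$. Interpolation with \eqref{ind}, for $l\ge\max(j,1000\,\omega_i)$, gives the last condition of \eqref{hyp}, with constants depending only on $\omega_i$.

Thus there is a threshold $\lambda(\omega_i)$ above which the proposition provides $v$. Set $U^{i+1}=U^i+S_\kappa v$ with $\kappa=\lambda_i^{1.96}$. Since $\|v-S_\kappa v\|_1=O(\lambda_i^{-\infty})$, after increasing $\lambda(\omega_i)$ we have
$$\|v\|_0\le\lambda_i^{-0.4\omega_i},\qquad\|\Phi_\sigma(U^{i+1})\|_0\le2\lambda_i^{C_0-2\omega_i}\le\lambda_{i+1}^{-\omega_i-1}.$$
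Put $\omega_{i+1}=\omega_i+1$ if $\lambda_{i+1}\ge\lambda(\omega_i+1)$, and $\omega_{i+1}=\omega_i$ otherwise. For small $\sigma$ we have $\lambda_0\ge\lambda(\omega_0)$, so the construction never stops, and $\omega_i\to\infty$. By \eqref{ind}, $U^i$ converges in $C^\infty(B)$ to a solution, whose distance to $U^0$ in $C^k$ is at most $C\lambda_0^{-0.38\omega_0}\le\lambda_0^{-\omega_0/3}$.
\end{proof}

\section{Oscillations away from the multiple characteristics}

We begin the proof of Proposition \ref{step}.

\medbreak
\noindent{\sl Choice of the frequencies.}
A {\sl chart} is a narrow open convex cone around a point of $\Sigma$, together with orthonormal coordinates $x=(x_1,x')$ in which $\D_{\xi_1}p\ne0$ on the cone. In a chart, $\Sigma$ is a graph $\xi_1=\tau_*(\xi')$, with $\xi'\ne0$.

\begin{lemma}\label{arcs}
There are finitely many smooth compact arcs $\xi_\alpha:I_\alpha\to\Sigma$, each in a chart, a closed cone $\cC$ with $\cC\cap Z=\{0\}$, and $c>0$, with the following properties.

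{\rm(i)} For $\zeta$ in an open cone $\cV_\alpha$, the equation $dp(\xi_\alpha(s))\zeta=0$ has a simple root $s_\alpha(\zeta)$, interior to $I_\alpha$ and smooth in $\zeta$. For all $\zeta\ne0$,
\begin{equation}\label{part}
\Id=M(\zeta)E(\zeta)+\sum_\alpha q\big(\xi_\alpha(s_\alpha(\zeta))\big)\gamma_\alpha(\zeta)+\sum_\nu\chi_\nu(\zeta)\Id .
\end{equation}
The matrix $E$, the rows $\gamma_\alpha$ and the finitely many scalars $\chi_\nu$ are smooth and positively homogeneous of degrees $-1$, $0$, $0$. Each $\gamma_\alpha$ is supported in $\cV_\alpha$, and each $\chi_\nu$ in a chart.

{\rm(ii)} Every sum, with arbitrary signs, of one, two or three covectors $t\xi_\alpha(s)$ with $|t-1|\le c$ belongs to $\cC$. Its length is at least $c$, except for the differences $t\xi_\alpha(s)-t'\xi_\alpha(s')$ within one arc, whose length is at least $c(|t-t'|+|s-s'|)$.
\end{lemma}

\begin{proof}
{\bf a)} For each unit $\zeta^0\in Z$, choose finitely many resonant covectors $\xi^0$ which give the spanning property. Through each of them draw an arc $\xi(s)$ in $\Sigma$, tangent to $\vartheta$. The root $s(\zeta)$ is then simple and defined near $\zeta^0$. Let
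$$S=\{t\xi(s):\ |t-1|\le\eps_1\}.$$
If the arc is short and $\eps_1$ is small, the secants of $S$ are close to the plane $\RR\xi^0+\RR\vartheta$. Hence
\begin{equation}\label{sec}
\mathrm{dist}(\xi-\wt\xi,Z)\ge c|\xi-\wt\xi|\qquad(\xi,\wt\xi\in S).
\end{equation}
The other signed sums of at most three points of $S$ are near $\pm\xi^0$, $\pm2\xi^0$ or $\pm3\xi^0$, and so stay away from $Z$.

Near $\zeta^0$, \eqref{part} can be solved without its last sum. Near a point of $\Sigma$ we use only the last sum, and near the other points we take $E=M^{-1}$. A partition of unity on the sphere gives (i), with finitely many arcs. Property (i) is preserved if an arc is replaced by overlapping subarcs, each multiplied by a positive constant.

{\bf b)} We use this freedom on one arc after another. Suppose that (ii) holds, with $t=1$, for the arcs already treated. Let $k$ be a large integer. Cover the next interval by $k^2$ equally spaced overlapping intervals of length $O(k^{-2})$, and multiply the $i$-th subarc by
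$$k^{3/2}\big(1+\eps_1(i\bmod k)/k\big).$$
The new arcs lie in $k^{3/2}S$ and have diameter $O(k^{-1/2})$. Their mutual distances are at least $ck^{1/2}$, because either their factors or their parameters $s$ differ by a relative amount $c/k$.

Consider a signed sum containing new covectors. By \eqref{sec}, its new part is at distance at least $ck^{1/2}$ from $Z$, unless this part is a difference within one new arc. In the first case the old part is bounded, and the sum avoids $Z$. In the second case there is at most one old covector. If there is one, the sum is within $O(k^{-1/2})$ of it or of its opposite, and again avoids $Z$. If there is none, \eqref{sec} applies. This completes the induction. Compactness and \eqref{sec} give (ii) for $t$ near $1$.
\end{proof}

We fix finitely many charts which include those of the lemma and cover $\cC\cap\Sigma$. We cover the rest of $\cC\setminus\{0\}$ by finitely many open cones on whose closures $M(\xi)$ is invertible for $\xi\ne0$. These choices are made before that of $\eps_0$.

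\medbreak
\noindent{\sl Regularization and phases.}
Let $U$ satisfy \eqref{hyp}. Put
$$\mu=\lambda^{1/(100n)},\qquad\mu_0=\mu^{1/(n+1)},\qquad\wt U=U_*+S_{\mu_0}(U-U_*).$$
A tilde marks the operators attached to $\wt U$. Their coefficients differ from those attached to $U$ by $O_\lambda(\mu_0^{2-k_0})$. We take $k_0$ so large that
\begin{equation}\label{diff}
\text{the two sets of coefficients differ by }O_\lambda(\lambda^{-6n-4}).
\end{equation}
We extend $\wt L$ to $\RR^n$ so that it equals $M(\D)$ outside $B_2$, and write $\wt M(x,\xi)=\sum\wt M_j(x)\xi_j$ for its principal part.

A function of $x$, and possibly of $s$, is called {\sl small} if its derivatives of order at most $k_0/2$ are $O(\eps_0)$ and those of order $k_0/2+j$ are $O(\mu_0^j)$. The constants in $O(\eps_0)$ must not depend on $\eps_0$, $\omega$ or $(A_j)$. A {\sl small symbol} of order $r$ is $|\zeta|^r$ times a function with these bounds for the derivatives $\D_x$ and $|\zeta|\D_\zeta$. The phases and polarizations below are obtained from the coefficients by a fixed number of differentiations, compositions, inversions and flows of vector fields. These operations are locally Lipschitz and satisfy tame estimates, with a fixed loss of derivatives \cite{Ham}. Hence, for $k_0$ large, each of these objects differs by a small term from its value at $(0,U_*)$.

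In a chart, $\det\wt M=0$ reads $\xi_1=\tau(x,\xi')$. For $\eps_0$ small, the problem
$$\D_1\phi=\tau(x,\D'\phi),\qquad\phi_{|x_1=0}=x'\cdot\theta$$
has a solution $\phi(x,\theta)$ on $|x_1|\le4$, homogeneous of degree one in $\theta$. The ray field $X=\D_1-\D_{\xi'}\tau(x,\D'\phi)\cdot\D'$ annihilates $\D_\theta\phi$. Choose real right and left null vectors $e(x,\theta)$ and $l(x,\theta)$ of $\wt M(x,d\phi)$, of degree zero, with $|e|=1$ on $x_1=0$. Solving a transport equation, we normalize them so that $l\wt M_1e=1$ and $l\wt Le=0$. Then
\begin{equation}\label{transp}
l\wt L(we)=Xw\quad\text{for scalar functions }w .
\end{equation}

The {\sl standard phases} of the chart are
$$\Psi(x,\zeta)=\phi(x,\zeta')+x_1\Delta,\qquad\Delta=\zeta_1-\tau_*(\zeta').$$
Here $\Psi-x\cdot\zeta$ is a small symbol of order one. Since $\det\wt M(x,d\Psi)$ is $\Delta$ times an elliptic symbol, $\wt M(x,d\Psi)^{-1}=O_\mu(1/|\Delta|)$. In the cones where $M$ is invertible, the standard phases are $x\cdot\zeta$. We always keep $\zeta$ in slightly smaller cones.

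We write $f\equiv g$ when $f-g$ can be made smaller than any power of $\lambda^{-1}$ fixed in advance. This is meant in the class $O_\kappa$ under discussion, after removing the oscillating factor if there is one. It will always be achieved by finitely many steps, each gaining a fixed power of $\lambda$. The number of steps affects the constants in the bounds for the solution, but not the exponents.

\medbreak
\noindent{\sl Geometric optics.}

\begin{lemma}\label{wkb}
Let $\kappa\ge\mu$ and $\kappa^2\le|\theta|\lambda^{-0.004}$. For $g=O_\kappa(1)$ there is $a=O_\kappa(1)$ with $\wt L(e^{i\phi}a)\equiv e^{i\phi}g$. If $|\theta|$ is of order $\Lambda$ and $b=O_\mu(1)$ is a function on $\RR^{n-1}$, there is a solution of $\wt LW\equiv0$ of the form
\begin{equation}\label{free}
W=e^{i\phi}\big(b(\D_\theta\phi)\,e+O_\mu(\mu^2/\Lambda)\big).
\end{equation}
\end{lemma}

We call $b$ the {\sl profile} of $W$.

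\begin{proof}
We have $e^{-i\phi}\wt Le^{i\phi}=i\wt M(x,d\phi)+\wt L$. Solve $Xw=lg$ with $w=0$ on $x_1=0$. By \eqref{transp} there is $a_1=O_\kappa(\kappa/|\theta|)$ with $i\wt Ma_1=g-\wt L(we)$. The amplitude $we+a_1$ leaves the error $\wt La_1=O_\kappa(\kappa^2/|\theta|)$, and we iterate. For \eqref{free}, begin with $g=0$ and $w=b(\D_\theta\phi)$.
\end{proof}

Since $\Lambda<\lambda^2$, we also need amplitudes which vary faster than this lemma allows.

\begin{lemma}\label{high}
Let $\Psi=\Psi(\cdot,\zeta)$ be a standard phase with $\lambda^{1.01}\le|\zeta|\le\lambda^2$. For $g=O_\lambda(1)$ there is $a=O_\lambda(\lambda^{2n})$ with $\wt L(e^{i\Psi}a)\equiv e^{i\Psi}g$ on $B$. The same holds for $L$.
\end{lemma}

\begin{proof}
In the cones where $M$ is invertible, a Neumann series suffices. In a chart, expand the extension of $g$ as $\sum_{\eta\in\ZZ^n}g_\eta e^{i\eta\cdot x}$, where $|g_\eta|\le C_l(1+|\eta|/\lambda)^{-l}$ for all $l$. Put $\kappa_0=|\zeta|^{1/2}\lambda^{-0.004}$ and $\kappa=\kappa_0\lambda^{0.002}\le\lambda$. Since $\kappa_0^2\ge\lambda^{1.002}$, the terms with $|\eta|>\kappa_0^2$ can be dropped.

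Take a partition of unity $(\chi_z)$ on $B$, subordinate to balls of radius $1/\kappa_0$ and centers $z$. For each $z$ and $\eta$, define $\zeta^*$ by $d\Psi(z,\zeta^*)=d\Psi(z,\zeta)+\eta$, so that $|\zeta^*-\zeta|\le C|\eta|$. The function $\Psi+\eta\cdot x-\Psi(\cdot,\zeta^*)$ is critical at $z$, and its Hessian is $O_\mu(\kappa_0^2)$. Therefore
$$\chi_ze^{i\Psi+i\eta\cdot x}=e^{i\Psi(\cdot,\zeta^*)}O_{\kappa_0}(1).$$
If $|\Delta(\zeta^*)|\ge\kappa$, we solve the equation with this right hand side by a Neumann series, gaining $\kappa_0/\kappa$ at each step. Otherwise we include $e^{ix_1\Delta}$ in the amplitude and use Lemma \ref{wkb}. In both cases the solution has the form $e^{i\Psi(\cdot,\zeta^*)}O_\kappa(1)=e^{i\Psi}O_{\lambda+|\eta|}(1)$. The sums over $z$ and over $\eta$ each cost a factor $O(\lambda^n)$.

By \eqref{diff}, replacing $\wt L$ by $L$ creates an error with amplitude $O_\lambda(\lambda^{-1})$. We remove it by iteration.
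\end{proof}

A {\sl wave of frequency} $\xi$ is a function $e^{i\psi}a$ on $B$, with $\psi$ real and
$$|d\psi-\xi|\le C\eps_0|\xi|,\qquad\D^2\psi=O_\lambda(\lambda^2),\qquad a=O_\lambda(\lambda^C).$$
The constants $C$ do not depend on $\eps_0$, $\omega$ or $(A_j)$. They will be increased a fixed number of times.

\begin{cor}\label{waves}
Let $f$ be a wave of frequency $\xi\in\cC$, with $\lambda^{1.02}\le|\xi|\le\lambda^{1.99}$. Then $\Phi'v\equiv f$ has a solution which is a sum of $O(\lambda^n)$ waves of frequency $\xi$.
\end{cor}

\begin{proof}
Cut $f$ into pieces supported in balls of radius $1/\lambda$. On each ball, replace $\psi$ by a standard phase with the same differential at the center. The difference is absorbed in the amplitude, which stays in its class. Solve $LV\equiv\pi f$ by Lemma \ref{high}, and put $v=TV+Kf$.
\end{proof}

\section{Control of the mean field}

\noindent{\sl A continuous superposition of beats.}
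In the chart of the arc $\alpha$, write $\xi_\alpha=(\tau_*(\theta_\alpha),\theta_\alpha)$. The equation for $s_\alpha$ reads $\zeta_1=d\tau_*(\theta_\alpha(s))\zeta'$. Thus $(s,\eta)=(s_\alpha(\zeta),\zeta')$ are coordinates on $\cV_\alpha$, and the Jacobian $|\D_s\zeta_1|$ is comparable to $|\eta|$ on the support of $\gamma_\alpha$. For $h=0$ or $h=1/\Lambda$, put
$$\psi_\alpha(x,s,\eta)=\int_0^1\eta\cdot\D_\theta\phi\big(x,\theta_\alpha(s)+th\,\chi(\lambda^{-1.01}\eta)\,\eta\big)\,dt .$$
When $h=1/\Lambda$ and $|\eta|\le\lambda^{1.01}$, this is the phase $\phi(x,\Lambda\theta_\alpha+\eta)-\phi(x,\Lambda\theta_\alpha)$ of a beat. Denote by $\Psi_\alpha(x,\zeta)$ the same function in the variable $\zeta$. For large $\lambda$, $\Psi_\alpha-x\cdot\zeta$ is a small symbol of order one. The amplitude of the beat is
$$\beta_\alpha(x,s)=\wt\pi\wt G''\big(\wt T^0(d\phi)e\otimes d\phi,\ \wt T^0(d\phi)e\otimes d\phi\big)\quad\text{at }\theta=\theta_\alpha(s).$$
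The difference $\beta_\alpha-q(\xi_\alpha(s))$ is small, and we extend it beyond $B$.

\begin{lemma}\label{rep}
Let $\mu_0\le\kappa\le\lambda$, and suppose that $\|\D^\gamma f\|_{L^2(B)}\le C_\gamma\kappa^{|\gamma|}$ for all $\gamma$. Then, on $B$,
\begin{equation}\label{repr}
f=\wt LV+\sum_\alpha\iint e^{i\psi_\alpha(x,s,\eta)}\beta_\alpha(x,s)\,c_\alpha(s,\eta)\,d\eta\,ds,
\end{equation}
with $V=O_\kappa(\kappa^n)$. The scalar functions $c_\alpha$ vanish in fixed neighborhoods of $\eta=0$ and of the ends of $I_\alpha$, and
\begin{gather}
\iint|c_\alpha|^2\frac{d\eta\,ds}{|\eta|}\le C,\qquad|\D_s^jc_\alpha|\le C_{j,l}\,|\eta|\,\kappa^j\Big(1+\frac{|\eta|}\kappa\Big)^{-l},\label{c1}\\
|c_\alpha|\le C_*\|f\|_{n+1}|\eta|^{-n}.\label{c2}
\end{gather}
The constant $C_*$ is independent of $f$, $\eps_0$, $\omega$ and $(A_j)$.
\end{lemma}

\begin{proof}
{\bf a)} We use the following fact. Suppose that $\Psi-x\cdot\zeta$ is a small symbol of order one, up to a real function of $\zeta$ alone. Suppose that $a(x,\zeta)$ has fixed compact support in $x$ and bounded $x$-derivatives up to order $n+1$. Then
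\begin{equation}\label{schur}
c\mapsto\int e^{i\Psi}a\,c\,d\zeta\quad\text{is bounded on }L^2 .
\end{equation}
Indeed, integration by parts shows that its product with its adjoint has a kernel which is $O((1+|\zeta-\wt\zeta|)^{-n-1})$. Phases defined in a cone are first extended by cutting off $\Psi-x\cdot\zeta$.

Let $\Psi_\nu$ be the standard phase of the chart which contains the support of $\chi_\nu$. For $g$ supported in $B_3$, put
$$g_\alpha(\zeta)=(2\pi)^{-n}(1-\chi(\zeta))\int e^{-i\Psi_\alpha(y,\zeta)}g(y)\,dy,$$
and define $g_\nu$ in the same way. Since $p\not\equiv0$, $M(\D)$ has a fundamental solution $\mathcal E$. The operator
$$\cN g=-i(1-\chi(D))E(D)g+\mathcal E*\big(\chi(x/3)\chi(D)g\big)$$
satisfies $M(\D)\cN=\big(\chi+(1-\chi)ME\big)(D)$ on $B_3$.

{\bf b)} Next we treat the simple characteristics. Let $\Psi=\Psi_\nu$. The range of $\wt M(x,d\Psi)$ and the vector $\wt M_1e$ span $\RR^m$ when $\Delta=0$, hence throughout the narrow chart. So
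$$\Id=i\wt M(x,d\Psi)A'+\wt M_1e\,b,$$
with a matrix $A'$ of order $-1$ and a row $b$ of order $0$. Both are independent of $x$ up to small symbols. Let $y(t,x)$ be the point with first coordinate $t$ on the ray through $x$. Then
$$w=\int_0^{x_1}e^{i(t-x_1)\Delta}\,b(y(t,x),\zeta)\,dt$$
solves $(X+i\Delta)w=b$. Since $\wt M(x,d\Psi)e=\Delta\wt M_1e$, we get
$$e^{-i\Psi}\wt L(e^{i\Psi}ew)=\wt M_1e\,b+r_0,\qquad r_0=(\wt Le)w+\sum_{j\ge2}(\wt M_j+\D_{\xi_j}\tau\,\wt M_1)e\,\D_jw .$$
As $lr_0=0$, we can solve $i\wt M(x,d\phi)A''=-r_0$ with a smooth partial inverse of order $-1$. Put $A_\nu=A'+ew+A''$. The remaining error is $\wt LA'+(i\Delta\wt M_1+\wt L)A''$. The symbols $\wt LA'$, $\wt Le$ and $\D_xb$ are small, and $\D_1+i\Delta$ annihilates $e^{i(t-x_1)\Delta}$. Therefore
\begin{equation}\label{par}
\wt L(e^{i\Psi}A_\nu)=e^{i\Psi}\Id+e^{i\Psi}r(x,\zeta)+\int_0^{x_1}e^{i\phi(x,\zeta')+it\Delta}r'(t,x,\zeta)\,dt,
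\end{equation}
where $r$ and $r'$ are small symbols of order $-1$.

{\bf c)} Define
$$Pg=\wt L\Big(\cN g+\sum_\nu\int e^{i\Psi_\nu}A_\nu\chi_\nu g_\nu\,d\zeta\Big)+\sum_\alpha\int e^{i\Psi_\alpha}\beta_\alpha(x,s_\alpha(\zeta))\gamma_\alpha g_\alpha\,d\zeta .$$
Write $\chi(x)(P-\Id)\chi(\cdot/\frac32)=R_1+R_2$, where $R_2$ collects the terms containing $r$ and $r'$. Let $|g|_k=\sum_{|\gamma|\le k}\kappa^{-|\gamma|}\|\D^\gamma g\|_{L^2}$.

The fact \eqref{schur} applies to both error terms of \eqref{par}. For the second, we fix $x_1$ and use the variables $(t,x')$ and $(\Delta,\zeta')$. Hence $\|R_2\|_{L^2\to L^2}\le C\eps_0$. A derivative in $x$ costs a factor $|\zeta|+\mu_0$ and produces terms of the same two kinds. By integration by parts and \eqref{schur}, $\|(1+|\zeta|/\kappa)^k\chi_\nu g_\nu\|_{L^2}\le C_k|g|_k$. Since $r$ and $r'$ have order $-1$, it follows that
\begin{equation}\label{R2}
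|R_2g|_{k+1}\le C_k|g|_k .
\end{equation}

In the oscillatory integrals of $R_1$ we use Kuranishi's change of variables. Write $\Psi(x,\zeta)-\Psi(y,\zeta)=(x-y)\cdot\Xi$, with $\Xi=\int_0^1d_x\Psi(y+t(x-y),\zeta)\,dt$. Since $\Xi-\zeta$ is a small symbol of order one, $\Xi$ can replace $\zeta$. By \eqref{part}, the terms which are not small add up to the identity. Thus $R_1$ is the sum of an operator with a small smooth kernel and of one with kernel $\int e^{i(x-y)\cdot\Xi}a(x,y,\Xi)\,d\Xi$, where $a$ is compactly supported and small in $(x,y)$, uniformly in $\Xi$. Fourier expansion of $a$ in $(x,y)$ gives $\|R_1\|_{L^2\to L^2}\le C\eps_0$. Commuting with $\D_i$ replaces $a$ by $(\D_{x_i}+\D_{y_i})a$, so $j$-fold commutators have norm $O(\mu_0^j)$. Hence, for one small $\eps_0$ independent of $k$, $(\Id+R_1)^{-1}$ is bounded for every norm $|\cdot|_k$.

{\bf d)} Extend $f$ and solve $(\Id+R_1+R_2)g^0=f$ in $L^2$. By \eqref{R2} and induction, $|g^0|_k\le C_k|f|_k$ for all $k$. For $k\le n+1$, this argument uses only derivatives of the symbols which are uniformly bounded. It therefore also gives $\|g^0\|_{H^{n+1}}\le C\|f\|_{H^{n+1}}$. The function $g=\chi(\cdot/\frac32)g^0$ satisfies $Pg=f$ on $B$. This is \eqref{repr}, with $c_\alpha=|\D_s\zeta_1|\gamma_\alpha g_\alpha$.

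The first bound in \eqref{c1} follows from \eqref{schur}. The pointwise bounds follow by integration by parts in $y$, since $\D_s$ costs a factor $|\eta|+\mu_0$. In the same way $|g_\nu|+|\widehat g|\le C_l(1+|\zeta|/\kappa)^{-l}$, which gives $V=O_\kappa(\kappa^n)$.
\end{proof}

\noindent{\sl Positive intensities.}
Beats need carrier waves, and the mean force of the carriers must be balanced. Since $p\not\equiv0$, there is a real linear function $V_*$ with $M(\D)V_*=-\sum_\alpha\int q(\xi_\alpha(s))\,ds$. Apply Lemma \ref{rep}, with $h=0$ and $\kappa=\mu_0$, to the small function $f=-\wt LV_*-\sum\int\beta_\alpha\,ds$. Put $V^0=V_*+\mathrm{Re}\,V$ and
$$\rho_\alpha(z,s)=1+\mathrm{Re}\int e^{i\eta\cdot z}c_\alpha(s,\eta)\,d\eta,\qquad z\in\RR^{n-1}.$$
Then $V^0=O_\mu(\mu)$ and, on $B$,
\begin{equation}\label{bal}
\wt LV^0+\sum_\alpha\int_{I_\alpha}\rho_\alpha\big(\D_\theta\phi(x,\theta_\alpha(s)),s\big)\,\beta_\alpha(x,s)\,ds=0 .
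\end{equation}
By \eqref{c2}, $|\rho_\alpha-1|\le C\eps_0\le1/2$. By \eqref{c1}, the derivatives of order $j\ge1$ of $\rho_\alpha$ are $O(\mu_0^{n+j})=O(\mu^j)$. Thus $\rho_\alpha^{\pm1/2}=O_\mu(1)$ in $(z,s)$.

\medbreak
\noindent{\sl Discretization.}
Let $J=\lambda^{1.02}$, and let $Q$ be the integer part of $\lambda^{0.1}$. The index $j$ now runs over the $O(J)$ pairs $(\alpha,i)$ such that $i\in\ZZ$ and $s_j=i/J\in I_\alpha$. Put
$$t_j=1+(i\bmod Q)\frac QJ,\quad\xi_j=\Lambda t_j\xi_\alpha(s_j),\quad\theta_j=\Lambda t_j\theta_\alpha(s_j),\quad\phi_j=\phi(\cdot,\theta_j).$$
Within one arc, two distinct indices differ by at least $Q/J$ in $t_j$ or in $s_j$. By Lemma \ref{arcs},
\begin{equation}\label{sep}
|t_j-1|\le\lambda^{-0.82},\qquad|\xi_j-\xi_{j'}|\ge c\lambda^{1.03}\quad(j\ne j').
\end{equation}
Without the factors $t_j$, this separation would force $\Lambda>\lambda^2$.

Our unknown is $Y=(V,(a_j))$, with $V$ real. Bounds on $Y$ are uniform in $j$. With $W_j=e^{i\phi_j}a_j$, define
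$$\cF(Y)=LV+\frac1{J\Lambda^{2\ell+2}}\sum_j\pi\Phi''\big(TW_j,\overline{TW_j}\big),\qquad\cG(Y)=\big(e^{-i\phi_j}LW_j\big)_j,$$
and define $\wt\cF$, $\wt\cG$ likewise. The phases cancel in $\cF$, which is real. Its quadratic part is bounded on the class $O_\lambda$, and that of $\wt\cF$ is bounded on $O_\mu$ and on $O_\lambda$.

\begin{lemma}\label{lin}
Suppose that
$$a_j=\rho_\alpha^{1/2}\big(\D_\theta\phi(\cdot,\theta_j),s_j\big)\,e(\cdot,\theta_j)+O_\mu(\lambda^{-3/4}).$$
Let $\kappa=\mu$ or $\kappa=\lambda$. For real $f=O_\kappa(1)$ there is $\dot Y=O_\kappa(\kappa^n)$ such that $\wt\cF'(Y)\dot Y\equiv f$ and $\wt\cG(\dot Y)\equiv0$.
\end{lemma}

\begin{proof}
Represent $f$ by \eqref{repr} with $h=1/\Lambda$. By \eqref{c1}, the region $|\eta|>\lambda^{1.01}$ can be dropped. The integrand has compact support in $s$, and $\D_s$ costs a factor $\kappa\le J\lambda^{-0.02}$. By Poisson's formula, $\int ds$ can be replaced by $J^{-1}\sum_j$ with a negligible error. The same applies to $\iint|c_\alpha|^2$, so that
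\begin{equation}\label{l2}
J^{-1}\sum_j\|c_\alpha(s_j,\cdot)\|_{L^2(|\eta|\le\lambda^{1.01})}\le C\lambda^{0.505}.
\end{equation}

Let $W_{j,\eta}$ be the solution \eqref{free} with phase $\phi(\cdot,\theta_j+\eta)$ and profile $\rho_\alpha^{-1/2}(\cdot,s_j)$. Put
$$\dot V=\mathrm{Re}\,V,\qquad e^{i\phi_j}\dot a_j=\frac12\int_{|\eta|\le\lambda^{1.01}}W_{j,\eta}\,c_\alpha(s_j,\eta)\,d\eta .$$
Then $\dot Y=O_\kappa(\kappa^n)$ and $\wt\cG(\dot Y)\equiv0$. Moreover,
$$\Lambda^{-2\ell-2}\wt\pi\wt\Phi''\big(\wt TW_{j,\eta},\overline{\wt TW_j}\big)=e^{i\psi_\alpha(x,s_j,\eta)}\big(\beta_\alpha(x,s_j)+O_\mu(\lambda^{-3/4})\big).$$
Indeed, the factor $t_j$ changes the phase of the beat by $O_\mu(|\eta|^2|t_j-1|/\Lambda)$, and $2.02-0.82-1.95=-0.75$. Apart from the remainder in $a_j$, the errors in the amplitude are $O_\mu(|t_j-1|+\mu|\eta|/\Lambda+\mu^2/\Lambda)$, which is smaller.

We estimate the resulting error by \eqref{schur}, in the variables $(x',\eta)$ for fixed $x_1$ and $j$, and by \eqref{l2}:
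$$\|\wt\cF'(Y)\dot Y-f\|_{L^2(B)}\le C\mu^{n+1}\lambda^{-0.75+0.505}\le C\lambda^{-0.22}.$$
This error is also $O_\kappa(\kappa^n)$. Interpolating with Sobolev norms of high order, we see that $\lambda^{1/5}$ times the error satisfies the hypothesis of Lemma \ref{rep}. This hypothesis is all that we used about $f$, so we can iterate. Sobolev's inequality gives the final error in the class $O_\kappa$.
\end{proof}

\begin{prop}\label{mean}
For real $f=O_\lambda(\lambda^{-6n-1})$, there is $Y=O_\lambda(\mu)$ such that $\cF(Y)\equiv f$ and $\cG(Y)\equiv0$.
\end{prop}

\begin{proof}
{\bf a)} Let $Y^0$ consist of $V^0$ and of the solutions \eqref{free} with phases $\phi_j$ and profiles $\rho_\alpha^{1/2}(\cdot,s_j)$. Then $\wt\cG(Y^0)\equiv0$. The Riemann sums of \eqref{bal} have error $O_\mu(\mu/J)$, so \eqref{sep} gives $\wt\cF(Y^0)=O_\mu(\lambda^{-0.82})$. A Newton step, using Lemma \ref{lin} with $\kappa=\mu$, replaces an error $O_\mu(\delta)$ by $O_\mu(\mu^{2n}\delta^2)$. The total change in $Y$ is $O_\mu(\lambda^{-0.81})$, so the lemma remains applicable. We obtain $Y^1$ with $\wt\cF(Y^1)\equiv0$ and $\wt\cG(Y^1)\equiv0$.

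{\bf b)} In the class $O_\lambda$, the linear map $(\wt\cF'(Y^1),\wt\cG)$ has a right inverse modulo negligible terms, with loss $\lambda^{3n}$. One solves first for the second component by Lemma \ref{high}, and then for the first by Lemma \ref{lin}. By \eqref{diff}, $(\cF(Y^1)-f,\cG(Y^1))=O_\lambda(\lambda^{-6n-1})$. We correct $Y^1$ repeatedly with this fixed right inverse. By \eqref{diff} again, an error $O_\lambda(\delta)$ with $\delta\le\lambda^{-6n-1}$ is replaced by
$$O_\lambda\big(\lambda^{6n}\lambda^{-6n-1}\delta+\lambda^{3n+2}\lambda^{-6n-4}\delta\big)=O_\lambda(\delta/\lambda).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition $\ref{step}$]
Put $\delta^2=\lambda^{6n+1-\omega}$, and apply Proposition \ref{mean} to $f=-\delta^{-2}\pi\Phi_\sigma(U)$. Set
\begin{gather*}
w_j=J^{-1/2}\Lambda^{-\ell-1}TW_j,\qquad v_1=\sum_j(w_j+\overline w_j),\\
f_0=\delta^{-2}\Phi_\sigma(U)+\sum_j\Phi''(w_j,\overline w_j),\qquad v_0=TV-Kf_0 .
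\end{gather*}
We have $LW_j\equiv0$ and $LV+\pi f_0\equiv0$. By \eqref{TL}, $\Phi'v_1\equiv0$ and $\Phi'v_0\equiv-f_0$. Also $v_0=O_\lambda(\lambda^2)$.

The other quadratic terms,
$$f_2=\tfrac12\Phi''(v_1,v_1)-\sum_j\Phi''(w_j,\overline w_j),$$
are waves of frequencies $\pm(\xi_j+\xi_{j'})$, or $\xi_j-\xi_{j'}$ with $j\ne j'$. For differences within one arc this uses
$$|d\phi_j-d\phi_{j'}-(\xi_j-\xi_{j'})|\le C\eps_0|\theta_j-\theta_{j'}| .$$
By Lemma \ref{arcs} and \eqref{sep}, Corollary \ref{waves} applies to all of them. Taking real parts, we get a real $v_2$ with $\Phi'v_2\equiv-f_2$, which is a sum of waves with these frequencies.

The cubic terms
$$f_3=\Phi''(v_1,v_0+v_2)+\tfrac16\Phi'''(v_1,v_1,v_1)$$
have frequencies $\pm\xi_j$ or $\pm\xi_j\pm\xi_{j'}\pm\xi_{j''}$. These lie in $\cC$ and have length comparable to $\Lambda$. So $f_3$ is a sum of waves, and the corollary gives a real $v_3$ with $\Phi'v_3\equiv-f_3$.

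Let $v=\delta v_1+\delta^2(v_0+v_2)+\delta^3v_3$. The number of waves and their amplitudes are $O(\lambda^C)$, with $C$ depending only on $n$. Hence $v=O_\Lambda(\delta\lambda^C)$. In Taylor's expansion of $\Phi_\sigma(U+v)$, the terms of order at most three in $\delta$ cancel up to negligible errors. The rest is $O(\delta^4\lambda^C)$, with another such $C$. The proposition follows, with $C_0$ depending only on $n$.
\end{proof}

\section{Generic systems}

\begin{proof}[Proof of Theorem $\ref{generic}$]
By the Tarski--Seidenberg theorem, the set of $(\D_vF,\D_v^2F)$ for which (R) fails is semialgebraic, as are the sets considered below. It suffices to show that it has positive codimension.

{\bf a)} We first let $M$ range over all linear maps from $\RR^n$ to real $N\times N$ matrices. The properties of $M$ that we need are invariant under left multiplication by invertible matrices. If they are generic, they remain so when the coefficient of $\xi_0$ is normalized to $\Id$.

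Since $n\le N^2$, a generic $M$ is injective. By Sard's theorem, it is transversal on $\RR^n\setminus\{0\}$ to the manifolds of matrices of given rank. Then $Z\setminus\{0\}$ is the union of the sets $Z_k$ where the corank is $k$, for $2\le k<N$. Each $Z_k$ is empty or has dimension $n-k^2$, and Remark \ref{plane} applies.

{\bf b)} Let $\zeta\in Z_k$. Choose bases and a complement $E$ of $\RR\zeta$ so that
$$M(\zeta)=\begin{pmatrix}0&0\\0&\Id_{N-k}\end{pmatrix},\qquad M(\eta)=\begin{pmatrix}A&B\\C&D\end{pmatrix}(\eta)\quad(\eta\in E).$$
By transversality, $A$ maps $E$ onto the $k\times k$ matrices. At $\xi=\zeta+\eps\eta$, Schur's formula gives, up to a constant factor,
$$p=\eps^k\det(\Id+\eps D)\det S_\eps,\qquad S_\eps=A-\eps B(\Id+\eps D)^{-1}C .$$
Where $p=0$, it also gives
$$\D_\zeta p=\eps^{k+1}\det(\Id+\eps D)\,H_\eps,\qquad H_\eps=\mathrm{tr}\big(\mathrm{adj}(S_\eps)B(\Id+\eps D)^{-2}C\big).$$
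Suppose that $\det A$ and $H_0$ have a common zero at which their differentials are independent. The same is then true of $\det S_\eps$ and $H_\eps$ for small $\eps\ne0$, and we get a covector resonant with $\zeta$.

Let $E_1\subset E$ be the subspace on which $A$ has the form
$$A=\begin{pmatrix}s&0\\t&0\end{pmatrix}\oplus s\,\Id_{k-2}.$$
It is the sum of $E_0=\ker A$, of dimension $n-1-k^2$, and of a plane $E_2$ with coordinates $(s,t)$. On $E_1$ we have $\det A=0$, and $A$ has corank one when $s\ne0$. Moreover, on $E_1$,
$$H_0=s^{k-2}g,\qquad g=(sb_2-tb_1)\cdot c,$$
where $b_1,b_2$ are the first two rows of $B$ and $c$ is the second column of $C$. It is thus enough that the cubic form $g$ have a regular zero on $E_1$ with $s\ne0$. This is the case unless $g$ is divisible by $s$ or is the cube of a linear form. Indeed, $g$ otherwise has a simple real irreducible factor of odd degree, not proportional to $s$, and this factor has a suitable root on a generic line.

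If $g$ is a cube, it depends only on $(s,t)$, because it vanishes on $E_0$. So in both exceptional cases $b_1\cdot c$ vanishes on each vector of a basis of $E_0$. In addition, the restriction of $g$ to $E_2$ is a cube or is divisible by $s$. Since $N>k$, these are $n-k^2$ nontrivial algebraic conditions, and they bear on disjoint groups of coefficients of $(B,C)$.

The set of pairs $(M,\zeta)$ with $\zeta\in Z_k$ and $|\zeta|=1$ has dimension $nN^2+n-1-k^2$. The pairs with no resonant covector thus form a set of dimension less than $nN^2$. Hence, for generic $M$, every $\zeta\in Z\setminus\{0\}$ has a resonant covector.

{\bf c)} Fix such an $M$, with $\Id$ as the coefficient of $\xi_0$, and let $\zeta\in Z_k$. The covectors resonant with $\zeta$ form a manifold of dimension $n-2$, on which $\xi\mapsto\xi_x$ is finite to one. So we can choose $n-2$ of them with independent $\xi_x$. The tensors $e\otimes\xi_x$ are then independent, and by varying $\D_v^2F$ we can prescribe the $n-2$ vectors \eqref{q} arbitrarily. They fail to span the $k$-dimensional cokernel of $M(\zeta)$ only on a set of codimension $n-1-k$. This exceeds the dimension $n-1-k^2$ of the set of unit $\zeta\in Z_k$. Therefore (R) holds for generic $\D_v^2F$, and Theorem \ref{crit} applies.
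\end{proof}

\section{An example: isometric embeddings}

In this section we prove Theorem \ref{isom}. Identify $\RR^n$ with the Euclidean space
$$W=\Big\{\xi\in\RR^{n+1}:\ \sum_{k=0}^n\xi_k=0\Big\}.$$
Then $S^2W$ is the space of symmetric matrices of size $n+1$ with zero row sums. Let $\pi_*$ send such a matrix to its diagonal modulo constants, and put
$$M(\xi)\eta=\pi_*(\xi\otimes\eta+\eta\otimes\xi)=(2\xi_k\eta_k)_k\ \bmod\ \RR(1,\dots,1).$$
Up to a constant, $p(\xi)$ is the determinant of the form $\sum\xi_k\eta_k^2$ on $W$, that is
$$p(\xi)=\sum_k\prod_{l\ne k}\xi_l .$$
In particular $\pi_*$ is onto, and $\mathcal H=\ker\pi_*$ has dimension $n(n-1)/2$.

\begin{lemma}\label{flat}
The space $\mathcal H$ has a basis $(H^\mu)$ such that the tensor $\Gamma_{abcd}=\sum_\mu H^\mu_{ab}H^\mu_{cd}$ is totally symmetric.
\end{lemma}

\begin{proof}
We use a tensor known from the work of Grigoriev \cite{Gr} and Laurent \cite{Lau} on sums of squares. Let $\Gamma_{abcd}=\gamma_r$, where $r$ is the number of values which occur an odd number of times among $a,b,c,d$, and
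$$\gamma_0=1,\qquad\gamma_2=-\frac1n,\qquad\gamma_4=\frac3{n(n-2)} .$$
Its sums over one index vanish, and $\Gamma_{aacd}$ does not depend on $a$. Thus $\Gamma$ is a symmetric operator on $S^2W$ with range in $\mathcal H$. The space $\mathcal H$ is spanned by the orthogonal projector onto $W$ and by the elements of $S^2W$ with zero diagonal. On these, $\Gamma$ acts as multiplication by $(n+1)^2/n$ and by $2(1-2\gamma_2+\gamma_4)$ respectively. Both numbers are positive, so a suitably scaled orthogonal basis of eigenvectors has the required property.
\end{proof}

\begin{lemma}\label{res}
For $n\ge4$, condition {\rm(R)} holds if each $q(\xi)$ is a nonzero multiple of $\pi_*(\xi\otimes\xi)$.
\end{lemma}

\begin{proof}
{\bf a)} If exactly one coordinate of $\zeta$ vanishes, then $p(\zeta)\ne0$. If exactly two vanish, then $dp(\zeta)\ne0$. If none vanishes, we can write $p=\prod\zeta_k\sum1/\zeta_k$. So a nonzero $\zeta\in Z$ either has at least three zero coordinates, or has all the $|\zeta_k|$ equal. In particular $\dim Z\le n-3$.

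A nonzero linear form which annihilates the range of $M(\zeta)$ is a vector $A\in W\setminus\{0\}$ with $A_k\zeta_k$ independent of $k$. By Remark \ref{plane}, it is enough to find $\xi\in\RR^{n+1}$, with nonzero coordinates, at which
\begin{equation}\label{three}
\sum\xi_k=0,\qquad\sum1/\xi_k=0,\qquad\sum\zeta_k/\xi_k^2=0
\end{equation}
hold with independent differentials, and such that $\sum A_k\xi_k^2\ne0$.

{\bf b)} We choose two indices $i,j$ with $A_i+A_j\ne0$, in such a way that the form $b(w)=\sum_{k\in I}\zeta_kw_k^2$ is indefinite on $\{\sum_{k\in I}w_k=0\}$. Here $I$ is the set of the $n-1\ge3$ other indices.

Suppose that $\zeta$ has at least three zero coordinates. Then $A$ is supported on them, and we can take $i,j$ among them. Since $\sum_I\zeta_k=0$, the form $b$ has trace zero. It is not zero, so it is indefinite.

Otherwise we may assume that $\zeta_k=\pm1$, each sign occurring $r\ge3$ times, and $A$ is a multiple of $\zeta$. Take $\zeta_i=\zeta_j=1$. Then $b$ is negative on vectors supported on the minus signs. It is positive on the vector equal to $1/(r-2)$ on the plus signs and to $-1/r$ on the minus signs.

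The form $b$ has a regular zero $w^0$ with no vanishing coordinate. If not, $b$ would be a multiple of a product of two coordinates. Evaluating on differences of basis vectors, we would get $\zeta_k+\zeta_l=0$ for all pairs in $I$ but one. This forces $|I|=3$ and $\sum_I\zeta_k\ne0$, which happens in neither case.

{\bf c)} Put $\xi_k=\eps/w_k$ for $k\in I$. After multiplication by powers of $\eps$, \eqref{three} becomes a system in $(\xi_i,\xi_j,w)$ which is smooth at $\eps=0$. There it reads
$$\xi_i+\xi_j=0,\qquad\sum_Iw_k=0,\qquad b(w)=0 .$$
The point $(1,-1,w^0)$ is a solution with independent differentials, so it persists for small $\eps\ne0$. Finally $\sum A_k\xi_k^2\to A_i+A_j\ne0$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{isom}$]
Choose coordinates in which the metrics $g$ of $X$ and $\gamma$ of $Y$ are Euclidean at the origin. Indices now refer to an orthonormal basis of $W$. We look for the embedding in the form
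$$u(\sigma^3x)=\sigma^3w(x),\qquad w=(x+\sigma^2U',\ \sigma U'')\in\RR^n\times\RR^{n(n-1)/2}.$$
The equation is $\Phi_\sigma(U)=0$, where
$$\Phi_\sigma(U)_{ij}=\sigma^{-2}\big(\gamma(\sigma^3w)(\D_iw,\D_jw)-g_{ij}(\sigma^3x)\big).$$
This is smooth at $\sigma=0$, with $\Phi_0(U)_{ij}=\D_iU_j'+\D_jU_i'+\D_iU''\cdot\D_jU''$. By Lemma \ref{flat}, a solution $U_*$ of $\Phi_0=0$ is given by
$$U''_\mu=\tfrac12\sum H^\mu_{ij}x_ix_j,\qquad U_i'=-\tfrac16\sum\Gamma_{ijkl}x_jx_kx_l .$$

For a variation $v=(v',v'')$, put
$$V_i=\sigma^{-2}\gamma(\sigma^3w)\big(\D_iw,(\sigma^2v',\sigma v'')\big)=v_i'+\D_iU''\cdot v''+O(\sigma)v .$$
We use $(V,v'')$ as coordinates for $v$. Then $\Phi'v=\mathcal DV-Hv''$, where
$$(\mathcal DV)_{ij}=\D_iV_j+\D_jV_i+O(\sigma)V,\qquad H=2\,\D^2U''+O(\sigma).$$
At $(0,U_*)$, $H$ is an isomorphism onto $\mathcal H$. Let $\iota$ be a fixed right inverse of $\pi_*$. Near $(0,U_*)$, every symmetric matrix has a unique decomposition $f=\iota\pi f+H\varpi f$, which defines $\pi$ and $\varpi$. The identities \eqref{TL} hold with
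$$L=\pi\mathcal D,\qquad TV=(V,\varpi\mathcal DV),\qquad Kf=(0,-\varpi f).$$

At $(0,U_*)$ we have $\pi=\pi_*$, $L=M(\D)$ and
$$q(\xi)=2\,|\varpi(\xi\otimes e+e\otimes\xi)|^2\,\pi_*(\xi\otimes\xi).$$
This does not depend on $x$. The scalar factor is not zero, since $\xi\otimes e+e\otimes\xi$ is a nonzero element of $\mathcal H$. By Lemma \ref{res}, Assumption \ref{red} is satisfied. Theorem \ref{pert}, with $U_\sigma=U_*$, gives a smooth isometric immersion of the ball of radius $\sigma^3$ for small $\sigma>0$. It is an embedding near the origin.
\end{proof}

\end{document}
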